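# Continuity of local times of non-symmetric Markov processes: a proof of the Eisenbaum–Kaspi conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for the joint continuity of the local times of a Borel right process. No symmetry, duality, recurrence or translation invariance is assumed. This proves a 2007 conjecture of Eisenbaum and Kaspi. We also prove a majorizing measure theorem for the associated permanental processes. The proof uses Kron reduction and effective resistance of weight-balanced directed graphs in place of Gaussian isomorphism theorems.

## 1. Introduction

### Previous results

When does a Markov process have jointly continuous local times? Getoor and Kesten [GK] gave a necessary condition and a sufficient condition, with a gap between them. Barlow and Hawkes [BH, B] solved the problem for Lévy processes. Marcus and Rosen [MR92] solved it for strongly symmetric processes, using Dynkin's isomorphism theorem.

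Eisenbaum and Kaspi [EK07] attached a Gaussian process to a recurrent Borel right process with a Borel right dual. They proved that its continuity is sufficient for continuity of the local times. They obtained necessity only by also assuming a functional central limit theorem, and conjectured that this assumption is superfluous [EK07, Remark 1.4]. Marcus and Rosen [MR13] extended sufficiency to processes without a dual. To my knowledge, necessity has remained open.

Eisenbaum and Kaspi also asked for necessary and sufficient conditions for boundedness and continuity of permanental processes (see [MR13, §1]). The known results include chaining upper bounds [MR13, MR18], a solution for Lévy kernels [MR15], and Sudakov-type lower bounds under additional hypotheses [MR17].

For finite chains, the two-sided estimates of [DLP] require reversibility. Non-reversible upper bounds appear in [Le, DA].

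### New results

For a finite pseudometric space $(F,d)$, let
$$\gamma(F,d)=\inf\max_{x\in F}\sum_{n\ge0}2^{n/2}\operatorname{diam}\mathcal A_n(x)$$
be Talagrand's $\gamma_2$ functional. The infimum is over refining sequences of partitions with $|\mathcal A_0|=1$ and $|\mathcal A_n|\le2^{2^n}$, and $\mathcal A_n(x)$ is the cell containing $x$. For an infinite set, take the supremum over its finite subsets.

If $d$ is a pseudometric on a separable metric space $E$, put
$$\Gamma_d(x)=\inf\{\gamma(U,d):U\ni x\text{ open in }E\}\in[0,\infty].$$
The *majorizing measure condition* $\mathrm{MM}(d)$ says that $d$ is continuous and that every nonempty compact $K\subset E$ carries a probability measure $\mu$ with
$$\lim_{\varepsilon\to0}\sup_{x\in K}\int_0^\varepsilon\sqrt{\log\frac1{\mu(B_d(x,s))}}\,ds=0 .$$

Let $X$ be a Borel right process. Let $E$ be a set of states, each regular for itself, endowed with any separable metric. Let $T_y$ be the hitting time of $y$, and set
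$$\psi(x,y)=\mathbb E^xe^{-T_y},\qquad \delta(x,y)=\sqrt{1-\psi(x,y)\psi(y,x)} .$$
Since $\psi(x,z)\ge\psi(x,y)\psi(y,z)$, the function $\delta$ is a metric. Normalize the local times by $\mathbb E^x\int_0^\infty e^{-t}dL^y_t=\psi(x,y)$. Every other normalization has the form $n(y)L^y_t$. "Almost surely" means under every $\mathbb P^z$. The letters $c,C$ denote positive universal constants.

**Theorem A.** For $n:E\to(0,\infty)$, the following are equivalent.

1. $n(x)L^x_t$ has a version that is almost surely jointly continuous on $E\times[0,\infty)$.
2. $n$ is continuous and $\Gamma_\delta\equiv0$.
3. $n$ is continuous and $\mathrm{MM}(\delta)$ holds.

**Corollary B (the Eisenbaum–Kaspi conjecture).** Suppose $X$ is recurrent and has a Borel right dual, and that all states are regular and communicate. Let $\hat L$ be the local times normalized by the invariant measure. Fix a state $0$, and let $\phi$ be the centered Gaussian process with covariance $\mathbb E^x\hat L^y_{T_0}+\mathbb E^y\hat L^x_{T_0}$. Then $\hat L$ has a jointly continuous version on $E\times[0,\infty)$ if and only if $\phi$ has a continuous version on $E$.

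We also determine the size of the discontinuities.

**Theorem C.** Suppose $\delta$ is continuous. Let $Q\subset E$ be countable and dense, and let $o\in Q$. Almost surely, for all $t$ with $L^o_t>0$,
$$c\,\Gamma_\delta(o)\le\limsup_{Q\ni x\to o}\sqrt{L^x_t}-\sqrt{L^o_t}\le C\,\Gamma_\delta(o),$$
where $x=o$ is allowed in the limit. The local times indexed by $Q$ are almost surely locally bounded on $E\times[0,\infty)$ if and only if $\Gamma_\delta$ is finite everywhere.

Next, let $u$ be a kernel on a set $T$ whose finite principal submatrices are inverses of nonsingular M-matrices. Potential densities of transient Markov processes have this property [MR17]. For $\alpha>0$, the $\alpha$-permanental process $\theta$ is defined by
$$\mathbb E\,e^{-\sum_{x\in F}s_x\theta_x}=\det(I+u|_FS)^{-\alpha},\qquad S=\operatorname{diag}(s_x),$$
for finite $F\subset T$; see [EK09, MR17] for existence. Put $v_x=\sqrt{u(x,x)}$, and let $\rho$ be the metric of [MR18]:
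$$\rho(x,y)^2=v_x^2+v_y^2-2\sqrt{u(x,y)u(y,x)} .$$

**Theorem D.**

(a) If $T$ is countable, then, with constants depending only on $\alpha$,
$$\mathbb E\sup_x\sqrt{\theta_x}\asymp\sup_xv_x+\gamma(T,\rho).$$
The process is almost surely bounded if and only if the right side is finite.

(b) If $T$ is a separable metric space and $u$ is continuous, then $\theta$ has a continuous version if and only if $\Gamma_\rho\equiv0$.

The necessity statements and lower bounds are the new content. The sufficiency statements and upper bounds are essentially known [EK07, MR13, MR18], and we include short proofs in the present generality.

### Method

Sugiyama and Sato [SS] showed that Kron reduction of a directed Laplacian preserves weight balance and a directed effective resistance. They also showed that this resistance becomes a metric after rescaling to balance.

We reduce a balanced chain to a well-separated set. A Foster inequality then forces many long holding times, which gives a Sudakov bound. We combine this with a new concentration inequality to verify Talagrand's growth condition directly for local times.

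## 2. Tools from chaining

We use the following special case of Talagrand's partitioning theorem [T21, Theorem 2.9.1, with $r=672$].

**Growth theorem.** Let $\Phi\ge0$ be a nondecreasing function on the nonempty subsets of a finite metric space $(V,d)$. Suppose that
$$\Phi\Big(\bigcup_{i\le m}H_i\Big)\ge\frac a{24}\sqrt{\log m}+\min_i\Phi(H_i)$$
whenever $m\ge2$, the points $t_1,\dots,t_m$ have mutual distances at least $a>0$, and $\emptyset\ne H_i\subset B(t_i,a/336)$. Then $\gamma(V,d)\le C(\Phi(V)+\operatorname{diam}V)$.

We also use three standard facts about finite spaces [T21]:

- $\gamma(F,d)\asymp\inf_\mu\max_x\int_0^{\operatorname{diam}F}\sqrt{\log(1/\mu(B(x,s)))}\,ds$, the infimum being over probability measures.
- $\gamma(F,d_1+d_2)\le C(\gamma(F,d_1)+\gamma(F,d_2))$.
- $\gamma\ge\operatorname{diam}$ always, and $\gamma\le C\operatorname{diam}$ for subsets of $\mathbb R$.

The next lemma is the usual chaining bound.

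**Lemma 1.** Let $Q$ be countable. Let $(Z_x)_{x\in Q}$ take values in a separable normed space, with $\mathbb P(\|Z_x-Z_y\|>\lambda d(x,y))\le4e^{-\lambda^2}$ for all $\lambda>0$. For each integer $k\ge0$, with probability at least $1-2e^{-2^k}$,
$$\|Z_x-Z_y\|\le C\big(\gamma(Q,d)+2^{k/2}d(x,y)\big)\quad\text{for all }x,y\in Q.$$

*Proof.* By exhaustion we may take $Q$ finite. Take nearly optimal partitions and choose a representative in each cell. By a union bound, outside an event of probability $e^{-2^n}$, all representatives $x,y$ from levels $n$ and $n+1$ satisfy $\|Z_x-Z_y\|\le4\cdot2^{n/2}d(x,y)$. Intersect these events over $n\ge k$, and telescope from each point to its level-$k$ representative. ∎

For a centered Gaussian process on $E$ with canonical distance $d$,
$$\text{a continuous version exists}\iff\Gamma_d\equiv0\iff\mathrm{MM}(d).\tag{1}$$
To see this, recall that on compact sets continuity is equivalent to $\mathrm{MM}(d)$, and that $\gamma\asymp\mathbb E\sup$ [T87, T21]. So on compact sets continuity implies $\Gamma_d\equiv0$. The condition $\Gamma_d\equiv0$ can be tested on compact sets, since $\{x\}\cup\bigcup_kF_k$ is compact when the finite sets $F_k$ shrink to $x$. Finally, $\Gamma_d\equiv0$ implies continuity by Lemma 1.

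The last two conditions in (1) are local, and are unchanged by a locally bi-Lipschitz change of $d$. For $\mathrm{MM}$, cover a compact set by finitely many small compact pieces and average their measures.

## 3. Balanced chains

A *balanced chain* is an irreducible continuous-time Markov chain $Y$ on a finite set $V$, $|V|\ge2$, whose jump rates satisfy
$$r_x:=\sum_{y\ne x}r_{xy}=\sum_{y\ne x}r_{yx}.$$
Its Laplacian $\mathcal Lf(x)=\sum_yr_{xy}(f(x)-f(y))$ has zero row and column sums. Write
$$\ell^x_t=\int_0^t1_{\{Y_s=x\}}ds,\qquad R(x,y)=\mathbb E_x\ell^x_{T_y},\qquad d=\sqrt R .$$
Here $R$ is the directed effective resistance of [SS]. Let $D(H)$ be the $d$-diameter of $H\subset V$. The core of the paper is the following estimate.

**Theorem E.** There are universal constants $c_*,C_*>0$ such that, for every balanced chain, every initial law, every $o\in V$ and all $h,\lambda>0$,
$$\mathbb P\Big(\exists t:\ \max_x\ell^x_t\le h,\ \ \sqrt{\ell^o_t}\ge\big(\sqrt h-c_*\gamma(V,d)\big)_++(C_*+\lambda)D(V)\Big)\le4e^{-\lambda^2/4}.$$

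### 3.1 Kron reduction and resistance

The invariance under reduction and the metric property below are from [SS]. For non-reversible versions of Foster's theorem, compare [Te].

**Lemma 2.**

(a) The trace of $Y$ on $H\subset V$, that is, $Y$ watched only while in $H$, is balanced and has the same resistances between points of $H$.

(b) $R$ is a metric. For $x\ne y$ there is $\varphi:V\to[0,R(x,y)]$ such that $\ell^x_t-\ell^y_t+\varphi(Y_t)$ is a martingale.

(c) $\sum_{x\ne y}r_{xy}R(x,y)\le2(|V|-1)$.

*Proof.* (a) The Laplacian of the trace is the Kron reduction
$$\mathcal L_{HH}-\mathcal L_{HH^c}\mathcal L_{H^cH^c}^{-1}\mathcal L_{H^cH}.$$
Its column sums vanish because those of $\mathcal L$ do. Taking the trace changes neither the order of visits to $H$ nor the time spent at its points, so $R$ is unchanged.

(b) The range of $\mathcal L$ is $\mathbf 1^\perp$, so we can solve $\mathcal L\varphi=e_x-e_y$ with $\varphi(y)=0$. Dynkin's formula gives the martingale. Stopping it at $T_y$ gives $\varphi(z)=\mathbb E_z\ell^x_{T_y}\in[0,R(x,y)]$. Hence
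$$R(x,y)=\varphi(x)-\varphi(y)=\max\varphi-\min\varphi\quad\text{whenever }\mathcal L\varphi=e_x-e_y.\tag{2}$$
Symmetry and the triangle inequality follow by negating and adding solutions.

(c) Delete the row and column of one vertex from $\mathcal L$ to obtain $A$, and delete that coordinate from all vectors. Since the column sums of $\mathcal L$ vanish, (2) gives $R(x,y)=(e_x-e_y)^\top A^{-1}(e_x-e_y)$. By balance,
$$\sum r_{xy}(e_x-e_y)(e_x-e_y)^\top=A+A^\top=:2A_s,$$
and this matrix is positive definite. Write $A_s^{-1/2}AA_s^{-1/2}=I+K$, where $K$ is antisymmetric. The sum in (c) equals $2\operatorname{tr}(A_sA^{-1})=2\operatorname{tr}(I+K)^{-1}$. Every eigenvalue of $(I+K)^{-1}$ has real part at most $1$. ∎

### 3.2 Concentration

The next lemma abstracts the classical two-point estimate for local times (see [BG] and [EK07, Lemma 3.1]).

**Lemma 3.** Let $A,B$ be continuous nondecreasing adapted processes starting at $0$. Suppose $M=A-B+\beta$ is a càdlàg martingale, where $\beta$ takes values in a fixed interval of length $D^2>0$. For $h,v>0$ and $p>q\ge0$,
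$$\mathbb P(\exists t:\ A_t\wedge h-B_t\wedge h\ge v)\le2e^{-v^2/(4hD^2)},\tag{3}$$
$$\mathbb P(\exists t:\ \sqrt{A_t}\ge p,\ \sqrt{B_t}\le q)\le2e^{-(p-q)^2/(4D^2)}.\tag{4}$$
The same bounds hold with $A$ and $B$ exchanged.

*Proof.* We may assume $0\le\beta\le D^2$ and $v\le h$. Put
$$\lambda=\frac v{2hD^2},\qquad\kappa=\frac{\lambda}{1+\lambda D^2},\qquad Z=(1+\lambda\beta)e^{\kappa A-\lambda B}.$$
Integration by parts gives
$$dZ=e^{\kappa A-\lambda B}\big[\lambda\,dM+((1+\lambda\beta)\kappa-\lambda)\,dA-\lambda^2\beta\,dB\big].$$
Both drift terms are nonpositive. So $Z$ is a positive supermartingale, and $Z_0\le2$.

Suppose the event in (3) occurs at time $t$. At the earlier of $t$ and the first time $A$ reaches $h$, we have $A\le h$ and $A-B\ge v$. Since $\kappa\ge\lambda-\lambda^2D^2$, at that time
$$Z\ge e^{\lambda v-\lambda^2D^2h}=e^{v^2/(4hD^2)}.$$
The maximal inequality gives (3). For (4), take $h=p^2$ and $v=p^2-q^2\ge p(p-q)$. To exchange $A$ and $B$, use $-M$. ∎

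Fix $h>0$ for the rest of this section. For $o\in H\subset V$, define
$$\sigma_H=\inf\{t:\max_{x\in H}\ell^x_t>h\},\qquad W(H,o)=\sqrt{\ell^o_{\sigma_H}},\qquad w(H,o)=\sqrt{\mathbb E_o\ell^o_{\sigma_H}} .$$
The fluctuations of $W(H,o)$ are controlled by the diameter of $H$ alone, whatever its cardinality. Using the martingale of the expected remaining time is in the spirit of Aldous [A].

**Lemma 4.** If $D\ge D(H)$ and $D,\lambda>0$, then for every initial law
$$\mathbb P\big(|W(H,o)-w(H,o)|\ge(1+\lambda)D\big)\le4e^{-\lambda^2/4}.$$

*Proof.* The case $|H|=1$ is trivial. By Lemma 2(a) we may assume $H=V$. Write $\sigma=\sigma_H$ and $w=w(H,o)$.

For a vector of budgets $b\in[0,h]^H$, let
$$\sigma(b)=\min_x\inf\{t:\ell^x_t>b_x\},\qquad f(z,b)=\mathbb E_z\ell^o_{\sigma(b)} .$$
The function $f(z,\cdot)$ is nondecreasing. It is also continuous, by bounded convergence, because each inverse occupation time is almost surely continuous at any fixed level. Moreover,
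$$0\le f(o,b)-f(z,b)\le R(o,z)\le D^2.\tag{5}$$
For the first inequality, a chain started at $z$ only uses up budget before reaching $o$, and accumulates no time at $o$. For the second, let a chain started at $o$ run until $T_z$ and only then start charging the budgets. This can only delay stopping, and $\mathbb E_o\ell^o_{T_z}=R(o,z)$.

Let $b_t=h\mathbf 1-\ell_{t\wedge\sigma}$, and set
$$A_t=\ell^o_{t\wedge\sigma},\qquad B_t=w^2-f(o,b_t),\qquad\beta_t=f(Y_{t\wedge\sigma},b_t)-f(o,b_t).$$
Then $A$ and $B$ are continuous, nondecreasing and start at $0$, and $\beta_t\in[-D^2,0]$ by (5). By the Markov property,
$$A_t-B_t+\beta_t=\mathbb E[\ell^o_\sigma\mid\mathcal F_t]-w^2$$
is a martingale.

At time $\sigma$ the budget of the current state is zero, so $f(Y_\sigma,b_\sigma)=0$. By (5), $w^2-D^2\le B_\sigma\le w^2$, and hence $w-D\le\sqrt{B_\sigma}\le w$. Since $W(H,o)=\sqrt{A_\sigma}$, the result follows from (4), applied in both directions. ∎

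### 3.3 A Sudakov bound

Independent gamma variables were used for lower bounds in [MR17]. Kron reduction and Lemma 2(c) give control of their scales without further hypotheses.

**Lemma 5.** There is a universal $C_1$ with the following property. Let $F\subset V$ consist of $m\ge2$ points at mutual $d$-distances at least $a>0$. Let $o\in F$, $D\ge D(F)$, $p\ge C_1D$, and $\tau=\inf\{t:\ell^o_t\ge p^2\}$. Then
$$\mathbb P_o\Big(\max_{x\in F}\sqrt{\ell^x_\tau}\ge p+\frac a6\sqrt{\log m}-C_1D\Big)\ge\frac12 .$$

*Proof.* Let $G_N$ be a sum of $N\ge1$ independent standard exponentials. We first note that, for some universal $c_0>0$ and all $s\ge0$,
$$\mathbb E(\sqrt{G_N}-\sqrt N)^2\le1,\qquad\mathbb P(\sqrt{G_N}\ge\sqrt N+s)\ge c_0e^{-3s^2}.\tag{6}$$
The first bound follows from $\operatorname{Var}G_N=N$. For the second, $\sqrt{G_N}$ has density $\pi(y)=2y^{2N-1}e^{-y^2}/(N-1)!$. Stirling's inequality gives $\pi(\sqrt N)\ge2/e$. Also $(\log\pi)'(\sqrt N)\ge-1$, and $(\log\pi)''\ge-4$ on $[\sqrt N,\infty)$. Hence $\pi(\sqrt N+y)\ge(2/e)e^{-y-2y^2}$ for $y\ge0$. Integrate over $y\in[s,s+1]$.

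By Lemma 2(a) we may assume $V=F$. Lemma 2(c) gives $a^2\sum_xr_x\le2(m-1)$. So the set
$$J=\{x\ne o:r_x\le4/a^2\}$$
has at least $(m-1)/2$ elements. Also $1/r_x\le R(x,o)\le D^2$ for $x\ne o$.

Let $N_x$ be the number of visits to $x$ before $\tau$. Let $\mathcal G$ be generated by the jump chain and the holding times at $o$. The $N_x$ are $\mathcal G$-measurable. Given $\mathcal G$, the variables $r_x\ell^x_\tau$, $x\ne o$, are independent with the laws of $G_{N_x}$, where $G_0=0$.

Take $C_1\ge20$, and call $x\in J$ *good* if $\sqrt{N_x/r_x}>p-20D$. A good point has $N_x\ge1$. By Lemma 2(b) and (4),
$$\mathbb P_o\big(\sqrt{\ell^x_\tau}\le p-10D\big)\le2e^{-25}.$$
By (6) and Chebyshev's inequality,
$$\mathbb P_o\big(|\sqrt{\ell^x_\tau}-\sqrt{N_x/r_x}|\ge10D\big)\le1/100 .$$
So each $x\in J$ is good with probability at least $49/50$. By Markov's inequality, with probability at least $24/25$ there are at least $(m-1)/4$ good points.

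Condition on $\mathcal G$ and use (6) with $s=\frac13\sqrt{\log m}$. Since $1/\sqrt{r_x}\ge a/2$ on $J$, each good point independently satisfies
$$\sqrt{\ell^x_\tau}\ge p-20D+\frac a6\sqrt{\log m}$$
with probability at least $c_0m^{-1/3}$. This proves the lemma when $m$ exceeds a universal $m_0$. For $m\le m_0$, the point $x=o$ suffices once $C_1\ge\sqrt{\log m_0}$, because $a\le D$. ∎

### 3.4 Proof of Theorem E

Put $w(H)=\min_{o\in H}w(H,o)\le\sqrt h$. This is nonincreasing in $H$.

Let $a,m,H_1,\dots,H_m$ be as in the growth theorem. Write $H=\bigcup H_i$ and $\bar w=\max_iw(H_i)$. We claim that, with $C_2=C_1+5$,
$$w(H)\le\Big(\bar w-\frac a{24}\sqrt{\log m}\Big)_++C_2D(H).\tag{7}$$

Choose $o_i\in H_i$ attaining $w(H_i)$, and start the chain at $o_1$. The $o_i$ have mutual distances at least $a/2$, and $D(H_i)\le a/168$.

Apply Lemma 4 to each $H_i$ with $D=a/168$ and $\lambda=5\sqrt{\log m}$. We have $1+\lambda\le7\sqrt{\log m}$ and $4me^{-\lambda^2/4}\le1/8$. So with probability at least $7/8$,
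$$W(H_i,o_i)<q:=\bar w+\frac a{24}\sqrt{\log m}\quad\text{for all }i.\tag{8}$$

Now apply Lemma 5 to $\{o_1,\dots,o_m\}$, with base point $o_1$, $D=D(H)$ and
$$p=\Big(q-\frac a{12}\sqrt{\log m}\Big)_++C_1D(H).$$
With probability at least $1/2$, some $i$ has $\sqrt{\ell^{o_i}_\tau}\ge q$. If (8) also holds, then $\tau>\sigma_{H_i}\ge\sigma_H$, and so $W(H,o_1)\le p$. Therefore
$$\mathbb P_{o_1}(W(H,o_1)\le p)\ge3/8>4e^{-4}.$$
Lemma 4 with $\lambda=4$ now forces $w(H,o_1)\le p+5D(H)$. This proves (7).

Next we show that
$$w(V)\le\big(\sqrt h-c_*\gamma(V,d)\big)_++CD(V).\tag{9}$$
This is clear if $w(V)\le C_2D(V)$. Otherwise $w(H)\ge w(V)>C_2D(H)$ for every $H$, so the positive part in (7) never vanishes. Define
$$\Phi(H)=\sqrt h-w(H)+2C_2D(H),$$
which is nonnegative and nondecreasing. Since $D(H)\ge a/2\ge2D(H_i)$, inequality (7) gives
$$\Phi(H)\ge\sqrt h-\bar w+\frac a{24}\sqrt{\log m}+C_2D(H)\ge\frac a{24}\sqrt{\log m}+\min_i\Phi(H_i).$$
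The growth theorem yields (9).

Finally, let $o'$ attain $w(V)$, and let $o\in V$ be arbitrary. Lemma 2(b), optional stopping and (5) give
$$w(V,o)^2\le\mathbb E_o\ell^{o'}_{\sigma_V}+D(V)^2\le w(V)^2+D(V)^2 .$$
If $\max_x\ell^x_t\le h$, then $t\le\sigma_V$, so $\sqrt{\ell^o_t}\le W(V,o)$. Theorem E now follows from (9) and Lemma 4. ∎

## 4. Local times

### 4.1 Reduction to balanced chains

**Lemma 6.** Let $g$ be the Green matrix of a continuous-time chain with finite lifetime on a finite set $F\ni o$, $|F|\ge2$. Put
$$\delta(x,y)^2=1-\frac{g(x,y)g(y,x)}{g(x,x)g(y,y)} .$$
Suppose $g(o,x)=1$ and $\delta(o,x)\le1/2$ for all $x$. Then the chain that restarts at $o$ whenever it is killed is balanced, and $\delta\le d\le2\delta$. Moreover, $g+g^\top$ is positive semidefinite.

*Proof.* Let $A=g^{-1}$, and let $k=A\mathbf 1\ge0$ be the vector of killing rates. The restarted chain is irreducible, with Laplacian $\mathcal L=A-ke_o^\top$. From $e_o^\top g=\mathbf 1^\top$ we get $\mathbf 1^\top A=e_o^\top$ and $\mathbf 1^\top k=1$. Hence $\mathbf 1^\top\mathcal L=0$, which is balance.

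We also have $\mathcal Lg(e_x-e_y)=e_x-e_y$. Let $\psi(x,y)=g(x,y)/g(y,y)$ be the hitting probabilities of the killed chain. By (2),
$$R(x,y)=g(x,x)(1-\psi(y,x))+g(y,y)(1-\psi(x,y)).$$
Since $g(x,x)=1/\psi(o,x)\in[1,2]$, it follows that $\delta^2\le R\le4\delta^2$.

Finally, $A+A^\top$ is diagonally dominant, and $g+g^\top=g(A+A^\top)g^\top$. ∎

Return to $X$, and let $\mathbf e$ be an independent standard exponential time. Fix $o\in E$. For $\delta(o,x)\le1/2$, put
$$\Lambda^x_t=L^x_t/\psi(o,x).$$
Let $F\ni o$ be a finite set of such points. Kill $X$ at $\mathbf e$, and time-change it by the inverse of $\sum_{x\in F}\Lambda^x$. By the time-change theorem for right processes [Sh, §65], the result is a Markov chain on $F$. Its occupation times are the time-changed $\Lambda^x$, and its Green matrix is
$$g(x,y)=\psi(x,y)/\psi(o,y).$$
Lemma 6 applies, with the same $\delta$, and gives the following.

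> **(R)** Under any $\mathbb P^z$, the curve $(\Lambda^x_t)_{x\in F}$, $0\le t\le\mathbf e$, is a reparametrized initial segment of the occupation-time curve of a balanced chain on $F$ with $\delta\le d\le2\delta$.

Since $\mathbf e$ is independent of $X$ and unbounded, the almost sure statements proved below for $t\le\mathbf e$ hold on every bounded time interval. In this section, $\gamma$, $\Gamma$ and diameters refer to $\delta$.

### 4.2 Proof of Theorem C

**Lower bound.** We may assume $\Gamma(o)>0$. Let $U_k$ be the open ball of radius $1/k$ about $o$ in $E$. Since $\delta$ is continuous,
$$\operatorname{diam}U_k\to0,\qquad\gamma(Q\cap U_k)=\gamma(U_k)\ge\Gamma(o).$$
Fix positive rationals $p,q$ with $q<p+c_*\Gamma(o)$. For large $k$, let
$$\mathcal E_k=\{\exists t\le\mathbf e:\ L^o_t\ge p^2,\ \ \Lambda^x_t\le q^2\text{ for all }x\in Q\cap U_k\}.$$
Choose finite sets $F_k\subset Q\cap U_k$ containing $o$, with $\liminf\gamma(F_k)\ge\Gamma(o)$. Then $p-(q-c_*\gamma(F_k))_+$ is eventually bounded below by a positive number, while $\operatorname{diam}F_k\to0$. By (R) and Theorem E, $\mathbb P^z(\mathcal E_k)\to0$. The events $\mathcal E_k$ increase with $k$, so all of them are null.

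Suppose that for some $t\le\mathbf e$ we had $L^o_t>0$ and
$$\limsup_{x\to o}\sqrt{L^x_t}<\sqrt{L^o_t}+c_*\Gamma(o).$$
Then we could choose $p,q$ as above with $p<\sqrt{L^o_t}$ and $q>\limsup_{x\to o}\sqrt{L^x_t}$. Since $\psi(o,x)\to1$, the event $\mathcal E_k$ would occur for large $k$. This proves the lower bound.

**Upper bound.** Fix a countable base of $E$ consisting of nonempty open sets $U$ with $\operatorname{diam}U\le1/2$. For each $U$, define $\Lambda$ using a base point $o_U\in Q\cap U$. For $h>0$ let
$$Z_x=(\Lambda^x_{t\wedge\mathbf e}\wedge h)_{t\in[0,\infty]},$$
with the supremum norm. By (R), Lemma 2(b) and (3), Lemma 1 applies with the metric $4\sqrt h\,\delta$. So with probability at least $1-2e^{-2^k}$,
$$\|Z_x-Z_y\|\le C\sqrt h\,\big(\gamma(U)+2^{k/2}\delta(x,y)\big)\quad\text{for all }x,y\in Q\cap U.\tag{10}$$

Almost surely, for every $U$ and every rational $h$, (10) holds for some $k$. Also $|\Lambda^x_t\wedge h-L^x_t\wedge h|\le h(\operatorname{diam}U)^2$ on $U$. Letting $U$ shrink to a point, we conclude that almost surely, for all $x_0\in E$ and all rational $h>0$,
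$$\limsup_{Q\ni x,y\to x_0}\ \sup_{t\le\mathbf e}|L^x_t\wedge h-L^y_t\wedge h|\le C\sqrt h\,\Gamma(x_0).\tag{11}$$

Take $x_0=y=o$. Every rational $h$ with $L^o_t<h<\limsup_{x\to o}L^x_t$ satisfies $h-L^o_t\le C\sqrt h\,\Gamma(o)$. Hence $\sqrt h-\sqrt{L^o_t}\le C\Gamma(o)$, which gives the upper bound.

**Boundedness.** Suppose $\gamma(U)<\infty$. If $\sup_{x\in Q\cap U}L^x_{\mathbf e}=\infty$ and (10) holds, then
$$L^{o_U}_{\mathbf e}\ge h-C\sqrt h\,(\gamma(U)+2^{k/2}).$$
Letting $h\to\infty$ and then $k\to\infty$ shows that the supremum is almost surely finite. If $\Gamma$ is finite everywhere, such sets $U$ cover $E$, so the local times are locally bounded.

Conversely, suppose $\Gamma(x_0)=\infty$, where $x_0$ need not lie in $Q$. The lower bound, applied to $Q\cup\{x_0\}$ under $\mathbb P^{x_0}$, shows that the local times indexed by $Q$ are unbounded near $x_0$. ∎

### 4.3 Proof of Theorem A

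**1 ⇒ 2.** Let $y_k\to x$ and work under $\mathbb P^x$. By Kac's moment formula, $L^y_{\mathbf e}$ is zero with probability $1-\psi(x,y)$ and is otherwise standard exponential. The same formula gives $\mathbb E^x[L^x_{\mathbf e}L^y_{\mathbf e}]=\psi(x,y)+\psi(x,y)\psi(y,x)$. Hence
$$\mathbb E^x(L^x_{\mathbf e}-L^y_{\mathbf e})^2=2\delta(x,y)^2 .$$

By hypothesis, $n(y_k)L^{y_k}_{\mathbf e}\to n(x)L^x_{\mathbf e}>0$ almost surely. Comparing laws gives $\psi(x,y_k)\to1$ and $n(y_k)\to n(x)$. So $L^{y_k}_{\mathbf e}\to L^x_{\mathbf e}$ almost surely. The fourth moments are bounded, so the convergence also holds in $L^2$, and $\delta(x,y_k)\to0$.

Thus $n$ and $\delta$ are continuous, and $L$ has a jointly continuous version. Under $\mathbb P^o$ we have $L^o_1>0$, so Theorem C gives $\Gamma(o)=0$ for every $o$.

**2 ⇒ 1.** Since $\gamma\ge\operatorname{diam}$, the metric $\delta$ is continuous. By local boundedness and (11), almost surely, for every integer $N$, the map $Q\ni x\mapsto L^x\in C[0,N]$ has zero oscillation at every point of $E$. It therefore extends continuously to $E$. The same argument with $Q\cup\{x\}$ shows that the extension agrees almost surely with $L^x$ at each fixed $x$. Multiply by $n$.

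**2 ⇔ 3.** Both conditions imply that $\delta$ is continuous. Near a point $o$, Lemma 6 provides a Gaussian process with covariance $(g+g^\top)/2$, where $g(x,y)=\psi(x,y)/\psi(o,y)$. Its canonical distance is $\sqrt R$, which lies between $\delta$ and $2\delta$. Apply (1) and locality. ∎

### 4.4 Proof of Corollary B

Write $\hat L^x=n(x)L^x$ and $\hat R(x,y)=\mathbb E^x\hat L^x_{T_y}$. By [EK07, §2], $\hat R$ is finite and symmetric, and $\mathbb E(\phi_x-\phi_y)^2=2\hat R(x,y)$.

The strong Markov property gives $\mathbb E^x\hat L^x_{T_y\wedge\mathbf e}=n(x)\delta(x,y)^2$. The event $\{\mathbf e<T_y\}$ has $\mathbb P^x$-probability $1-\psi(x,y)\le\delta(x,y)^2$. Given this event, the expected further local time at $x$ before $T_y$ is at most $\hat R(x,y)$. Therefore
$$n(x)\delta^2\le\hat R\le n(x)\delta^2+\delta^2\hat R .$$

It follows that $\delta$ is continuous if and only if $\hat R$ is. By symmetry of $\hat R$, we also get $(1-\delta(x,y)^2)\,n(y)\le n(x)$ for all $x,y$. So when $\delta$ is continuous, $n$ is continuous, and $\delta$ and $\sqrt{\hat R}$ are locally bi-Lipschitz equivalent. The corollary follows from Theorem A and (1). ∎

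## 5. Permanental processes: proof of Theorem D

By [MR18], $\sqrt\theta$ is subgaussian with respect to $\rho$:
$$\mathbb P\big(|\sqrt{\theta_x}-\sqrt{\theta_y}|>C_\alpha\lambda\rho(x,y)\big)\le2e^{-\lambda^2}.$$
Lemma 1 and $\mathbb E\theta_x=\alpha v_x^2$ then give the upper bound in (a) and sufficiency in (b).

For the converses, put $\delta(x,y)^2=1-u(x,y)u(y,x)/(v_x^2v_y^2)$. This is unchanged by positive row and column scalings of $u$. Such scalings turn any finite principal submatrix into a Green matrix, so $\delta$ is a metric as before. From $\rho^2=(v_x-v_y)^2+2v_xv_y(1-\sqrt{1-\delta^2})$ we get
$$\sqrt{v_xv_y}\,\delta\le\rho\le|v_x-v_y|+\sqrt{2v_xv_y}\,\delta .\tag{12}$$
Let $\xi$ denote a $\mathrm{Gamma}(\alpha,1)$ variable, so that $\theta_x$ has the law of $v_x^2\xi$.

### Step 1: small sets

Let $F\ni o$ be finite, with $|F|\ge2$ and $\delta(o,x)\le1/2$ on $F$. Define
$$\tilde\theta_x=\frac{\theta_x}{v_x^2(1-\delta(o,x)^2)},\qquad g(x,y)=\frac{u(x,y)u(o,o)}{u(x,o)u(o,y)} .$$
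Then $\tilde\theta$ is $\alpha$-permanental with kernel $g$.

Since $g(\cdot,o)=g(o,\cdot)=1$, the M-matrix $A=g^{-1}$ satisfies $A\mathbf 1=e_o$. So Lemma 6 applies. It gives a balanced chain with Laplacian $\mathcal L=A-e_oe_o^\top$ and $\delta\le d\le2\delta$. Start this chain at $o$, and let $\tau(t)$ be the first time $\ell^o$ reaches $t$.

We use a decomposition of the type found in [EK09]. Let primes denote deletion of row and column $o$. Summing over the Poisson process of excursions from $o$ gives $\mathbb E\exp(-\sum_xs_x\ell^x_{\tau(t)})=e^{-t\Psi}$, where
$$\Psi=s_o+r_o-r_{o\,\cdot}\,(\mathcal L'+S')^{-1}\,r_{\cdot\,o}$$
is the Schur complement of $\mathcal L+S$ onto $o$. It vanishes at $S=0$. Hence
$$\det(I+gS)=\frac{\det(A+S)}{\det A}=(1+\Psi)\,\frac{\det(\mathcal L'+S')}{\det\mathcal L'} .$$
Raising this to the power $-\alpha$ shows that $\tilde\theta$ has the law of $\ell_{\tau(\xi)}+\theta'$. Here $\theta'\ge0$ is permanental with kernel $(\mathcal L')^{-1}$, we set $\theta'_o=0$, and $\theta'$, $\xi$ and the chain are independent.

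Theorem E now gives
$$\mathbb P\big(\max_F\tilde\theta\le h\ \big|\ \tilde\theta_o\ge p^2\big)\le4e^{-\lambda^2/4}\tag{13}$$
whenever $p\ge(\sqrt h-c_*\gamma(F,\delta))_++2(C_*+\lambda)\operatorname{diam}(F,\delta)$.

### Step 2: necessity in (b)

Suppose $\theta$ is continuous and $\Gamma_\delta(o)>0$. Choose $h$ with $1<\sqrt h<1+c_*\Gamma_\delta(o)$. Choose finite sets $F_k\ni o$ shrinking to $o$, with $\liminf\gamma(F_k,\delta)\ge\Gamma_\delta(o)$.

By (13), $\mathbb P(\max_{F_k}\tilde\theta\le h\mid\tilde\theta_o\ge1)\to0$. By continuity, the same probability tends to $\mathbb P(\xi\le h\mid\xi\ge1)>0$. This contradiction shows that $\Gamma_\delta\equiv0$. Then (12), continuity of $v$ and the facts in §2 give $\Gamma_\rho\equiv0$.

### Step 3: the lower bound in (a)

Let $p_0=2(C_*+4)$ and $\varepsilon=\frac14\mathbb P(\xi\ge p_0^2)$. We prove that, for finite $T$,
$$\mathbb P\big(\max_T\sqrt\theta>M\big)\le\varepsilon\quad\Longrightarrow\quad\max_Tv+\gamma(T,\rho)\le C_\alpha M.\tag{14}$$
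Together with Markov's inequality, this gives the lower bound in (a). It also shows that almost sure boundedness forces the right side in (a) to be finite.

Assume the hypothesis of (14). The one-point laws give $v_x\le M$ for all $x$.

*Small sets.* Let $F$ be as in Step 1, with $v\ge b>0$ on $F$. Apply (13) with $\sqrt h=c_*\gamma(F,\delta)$, $\lambda=4$ and $p=p_0$. Then $\max_F\tilde\theta>h$ with probability at least $2\varepsilon$. Since $\theta_x\ge\frac34b^2\tilde\theta_x$,
$$b\,\gamma(F,\delta)\le CM.\tag{15}$$

*Separated sets.* Let $N$ consist of $m$ points at mutual $\delta$-distances at least $1/2$, with $v\ge b>0$ on $N$. Put
$$G=u|_N,\qquad A=G^{-1},\qquad\hat A=\operatorname{diag}(G^\top\mathbf 1)\,A\,\operatorname{diag}(G\mathbf 1).$$
The matrix $\hat A$ has positive row and column sums. Adjoin a vertex $\partial$, using the row sums as rates into $\partial$ and the column sums as rates out of $\partial$. This produces a balanced chain whose Green matrix, when killed at $\partial$, is $\hat G=\hat A^{-1}$.

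For distinct $x,y\in N$ we have $R(x,\partial)=\hat G_{xx}$ and
$$R(x,y)\ge\mathbb E_x\ell^x_{T_y\wedge T_\partial}=\hat G_{xx}\,\delta(x,y)^2\ge\hat G_{xx}/4 .$$
Lemma 2(c) gives
$$\sum_xA_{xx}v_x^2=\sum_x\hat A_{xx}\hat G_{xx}\le8m .$$
So at least $m/2$ points satisfy $A_{xx}\le16/b^2$.

By [MR17, Theorem 1.1], $(\theta_x)_{x\in N}$ stochastically dominates $(\xi_x/A_{xx})_{x\in N}$, where the $\xi_x$ are independent copies of $\xi$. Hence
$$\mathbb P(\xi\le16M^2/b^2)^{m/2}\ge1-\varepsilon\ge3/4 .$$
Since $\mathbb P(\xi>t)\ge c_\alpha e^{-2t}$ and $b\le M$, we conclude that
$$\log m\le C_\alpha M^2/b^2.\tag{16}$$

*Gluing.* For $k\ge1$, let $S_k=\{x:2^{-k}M<v_x\le2^{1-k}M\}$. Partition each nonempty $S_k$ into $m_k$ cells of $\delta$-radius at most $1/2$, centered at the points of a maximal $1/2$-separated subset. By (16), $\log m_k\le C_\alpha4^k$.

By (12), (15) and the facts in §2, each cell $F$ has $\gamma(F,\rho)\le CM$. So it carries a probability measure $\mu_F$ with
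$$\int_0^\infty\sqrt{\log\frac1{\mu_F(B_\rho(x,s))}}\,ds\le CM\qquad\text{for all }x\in F .$$

Let $x_*$ minimize $v$ on $T$. Choose a probability measure $\mu$ on $T$ with $\mu(\{x_*\})\ge1/2$ and $\mu\ge2^{-k-1}m_k^{-1}\mu_F$ for every cell $F\subset S_k$. For $x\in F\subset S_k$ we have $\rho(x,x_*)\le2v_x\le2^{2-k}M$. Also $\operatorname{diam}(T,\rho)\le2M$. Splitting the integral at $s=2^{2-k}M$ gives
$$\int_0^{2M}\sqrt{\log\frac1{\mu(B_\rho(x,s))}}\,ds\le CM+2^{2-k}M\sqrt{\log(2^{k+1}m_k)}+2M\sqrt{\log2}\le C_\alpha M .$$
Hence $\gamma(T,\rho)\le C_\alpha M$. This proves (14) and Theorem D. ∎
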